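\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathrm k}
\newcommand{\CO}{\mathcal O}
\newcommand{\CK}{\mathcal K}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[The dual representation of a spherical variety]{The dual representation of a spherical variety with the almost multiplicity-one property}
\author{Claude}
\date{Autonomous unpublished manuscript}

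\begin{abstract}
Let $H\backslash G$ be a spherical variety whose dual group is the whole of $\check G$. Over a finite field these are, up to a separability condition, the varieties with the almost multiplicity-one property. Sakellaridis and Wang expressed the IC function on the arc space of an affine embedding of $H\backslash G$ through a certain crystal. They conjectured that this crystal comes from a representation of $\check G$, so that the IC function gives an $L$-factor, and they proved this in the minuscule case. We prove the conjecture in general. The representation is symplectic and explicit, and the elements of its crystal are obtained by intersecting Mirkovi\'c--Vilonen cycles with a few orbit closures of the arc group of $H$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $H$ be a connected spherical subgroup of a connected reductive group $G$. Over a finite field, the functions on $H\backslash G$ have been studied by Lusztig \cite{Lu}, Reeder \cite{Re} and Shi \cite{Sh}, among others. Chen, Shi and Tan \cite{CST} say that $(G,H)$ has the \emph{almost multiplicity-one property} if the proportion of irreducible representations of $G(\mathbb F_{q^m})$ with a one-dimensional space of $H(\mathbb F_{q^m})$-invariants tends to $1$ as $m\to\infty$. They characterize this property by the stabilizers of $H$ on the flag variety. Their criterion corresponds in characteristic $0$ to the condition that the dual group \cite{SV} of $H\backslash G$ is $\check G$.

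The interest of this class comes from relative Langlands duality \cite{BZSV}. A variety in the class should be dual to a symplectic representation of $\check G$, and its periods should be governed by the $L$-function of that representation. The criterion does not produce the representation. When $H$ is reductive, it can be read off from unramified computations \cite{Sa2,WZ}. In general one has to embed $H\backslash G$ in an affine variety $X$, which is usually singular, and replace the characteristic function of the integral points by the IC function of the arc space of $X$. Sakellaridis \cite{Sa1} proposed that this function always gives an $L$-factor. Such formulas were proved for horospherical spaces in \cite{BFGM} and for $L$-monoids in \cite{BNS}.

The main result for our class is due to Sakellaridis and Wang \cite{SW}. They express the IC function by a product over a finite set $\fB$ of irreducible components of certain subvarieties of the affine Grassmannian, and they make $\fB$ into a seminormal crystal. They conjecture that $\fB$ is the crystal of a representation of $\check G$ \cite[\S1.1, \S7.1]{SW}. This is what is needed for the product to be an $L$-factor. They prove it when the coweights attached to the colors are minuscule, which includes the case of reductive $H$. Otherwise their method does not determine the multiplicities of the non-extremal weights. To our knowledge the conjecture has remained open outside the minuscule case, and in this paper we prove it.

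\subsection{Main results and examples}\label{ss-main}
Let $\kk$ be an algebraically closed field of any characteristic. Let $G$ be a connected reductive group over $\kk$, and let $H$ be a smooth connected closed subgroup. Fix a Borel pair $(B,T)$ such that $HB$ is open in $G$. For a simple root $\alpha$, let $P_\alpha\supset B$ be the corresponding parabolic subgroup of semisimple rank one.

\begin{defn}\label{def-T}
The pair $(G,H)$ is \emph{of type T} if
\begin{itemize}
\item[(T1)] the group scheme $H\cap B$ is trivial, and
\item[(T2)] $H\cap P_\alpha$ is a torus for every simple root $\alpha$.
\end{itemize}
\end{defn}

These are the pairs considered in \cite{SW}. Over a finite field, and given (T1), condition (T2) is equivalent to the almost multiplicity-one property (Proposition \ref{prop-amo}).

Suppose that $(G,H)$ is of type T. A \emph{color} is an irreducible component $D$ of the complement of $HB/B$ in $G/B$. For a character $\chi$ of $B$, let $f_\chi$ be the rational function on $G$ with $f_\chi(hb)=\chi(b)$. Define $\nu_D\in X_*(T)$ by letting $\langle\chi,\nu_D\rangle$ be the order of $f_\chi$ along the preimage of $D$.

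We call the pair \emph{normalized} if $H\backslash G$ is quasi-affine and the $\nu_D$ are linearly independent. This can always be arranged by multiplying $G$ by a torus, which changes neither $H$ nor $G/B$ (Lemma \ref{lem-normalize}). For a normalized pair, fix a linear form $\len:X_*(T)\to\mathbb Q$ with $\len(\nu_D)=1$ for all $D$, and call it the \emph{length}. Put
$$
\Theta=\{\text{dominant $W$-conjugates of the }\nu_D\},\qquad
V_H=\bigoplus_{\theta\in\Theta}V_\theta ,
$$
where $V_\theta$ is the irreducible representation of $\check G$ with highest weight $\theta$. For a pair that is not normalized, $V_H$ denotes the restriction to $\check G$ of the representation attached to its normalization.

Let $\Gr$ be the affine Grassmannian of $G$, with Schubert cells $\Gr^\theta$ and semi-infinite orbits $S^\lambda$. The irreducible components of $S^\lambda\cap\Gr^\theta$ are the \emph{Mirkovi\'c--Vilonen (MV) cycles} of weight $\lambda$ in $\Gr^\theta$. Let $\Gr_H\subset\Gr$ be the affine Grassmannian of $H$, and put
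$$
Y^\lambda=\Gr_H\cap S^\lambda .
$$
These are the central fibres of the Zastava models of $H\backslash G$. A closed irreducible subvariety of $Y^\lambda$ of dimension $(\len\lambda-1)/2$ is called a \emph{critical component} of weight $\lambda$. Let $\fB^+$ be the set of all critical components. The crystal $\fB$ is the union of $\fB^+$ and a formal dual copy of it; we recall its operators in Section \ref{ss-conclusion}.

\begin{thm}\label{thm-main}
Let $(G,H)$ be a normalized pair of type T.
\begin{itemize}
\item[(i)] The representation $V_H$ is symplectic. The sum $V_H^+$ of its weight spaces of positive length is a Lagrangian subspace.
\item[(ii)] For $\lambda\neq0$, the set $Y^\lambda$ is empty or a variety of dimension at most $(\len\lambda-1)/2$.
\item[(iii)] For each $\theta\in\Theta$, exactly one irreducible component $Z_\theta$ of $\Gr_H\cap\Gr^\theta$ has dimension $(\len\theta-1)/2$. The assignment
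$$
(\theta,\fz)\longmapsto\overline{Z_\theta\cap\fz}
$$
is a weight-preserving bijection onto $\fB^+$ from the set of pairs in which $\theta\in\Theta$ and $\fz$ is an MV cycle in $\Gr^\theta$ whose weight has positive length. In particular, the number of critical components of weight $\lambda$ is the multiplicity of $\lambda$ in $V_H^+$.
\item[(iv)] The crystal $\fB$ is isomorphic to the crystal of $V_H$.
\end{itemize}
\end{thm}

Part (iv) is the conjecture of Sakellaridis and Wang for the open orbit. The contribution of the boundary of an affine embedding was determined in \cite{SW}, so we obtain the following statement, made precise in Corollary \ref{cor-L}.

\begin{cor}\label{cor-intro}
Let $X$ be an affine embedding of $H\backslash G$ over $\mathbb F_q$ as in \cite{SW}. There is an explicit symplectic representation $V_X$ of $\check G$, containing $V_H$, such that the Plancherel density of the IC function of $X(\mathbb F_q[[t]])$ is a constant multiple of
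$$
\frac{L(\frac12,\chi,V_X)}{L(1,\chi,\check{\mathfrak g})}.
$$
\end{cor}

The main step is an irreducibility theorem, which holds for a much larger class of spherical subgroups.

\begin{thm}\label{thm-irred}
Suppose only that $\operatorname{Lie}H+\operatorname{Lie}B=\operatorname{Lie}G$ and that $H\cap B$ is connected. Let $Z\subset\Gr^\theta$ be an irreducible locally closed subset stable under $H(\kk[[t]])$. Then the intersection of $Z$ with an MV cycle of weight $\lambda$ in $\Gr^\theta$ is either empty or irreducible of dimension $\dim Z-\langle\rho,\theta-\lambda\rangle$.
\end{thm}

Non-minuscule pairs of type T exist for every simple group of rank at least two.

\begin{exmp}\label{ex-rho}
Let $G$ be adjoint, and let $U^-$ be a maximal unipotent subgroup. Let $\psi:U^-\to\mathbb G_a$ be the sum of the simple root coordinates, and put $H=\check\rho(\Gm)\ltimes\ker\psi$. This group acts simply transitively on the locus $\psi\ne0$ in the big cell $U^-$ of the flag variety, so (T1) holds. Each negative simple root subgroup meets that locus. Hence each group in (T2) is conjugate to $\check\rho(\Gm)$, and the pair is of type T.

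By Lemma \ref{lem-colors}, the colors have coweights $\check\rho$ and $\check\alpha-\check\rho$, with $\alpha$ simple. In the normalization $G\times\Gm$ one finds $\Theta=\{(\check\rho,1),(\check\rho,-1)\}$, so that $V_H=V_{\check\rho}\oplus V_{\check\rho}$. Thus there are exactly $2^{\dim U^-}$ critical components. For $\mathrm{PGL}_3$ there are eight, and two of them have the same non-extremal weight. For $E_8$ there are $2^{120}$.
\end{exmp}

\begin{rmk}
The bound in Theorem \ref{thm-main}(ii) and the crystal operators are due to Sakellaridis and Wang, who follow the rank one reduction of Braverman and Gaitsgory \cite{BG}. We give proofs that work in every characteristic. Lemma \ref{lem-trans} is a variant of Kleiman's theorem \cite{Kl}. For reductive $H$, cycles like $Z_\theta$ also occur in the work of Liu and Wang \cite{LW} on higher periods.

The new point is to ask which Schubert cell contains the generic point of a critical component.By transversality, the component then lies generically in a unique MV cycle of that cell, and this defines a map of crystals. Corollary \ref{cor-intro} keeps the restrictions on the characteristic made in \cite{SW}. We do not treat the $L$-factor when the dual group is smaller than $\check G$.
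\end{rmk}

\subsection{Structure of this paper}
Section \ref{sec-MV} collects the facts on MV cycles that we use. Theorem \ref{thm-irred} is proved in Section \ref{sec-irred}. In Section \ref{sec-colors} we compare Definition \ref{def-T} with the almost multiplicity-one property and describe the colors. Section \ref{sec-critical} classifies the critical components and ends with the proof of Theorem \ref{thm-main}. The results of \cite{SW} enter only in Section \ref{sec-L}, where we pass to $L$-factors.

\subsection{Convention}
Put $\CO=\kk[[t]]$ and $\CK=\kk((t))$, so that $\Gr=G(\CK)/G(\CO)$. Its base point is $e$, and all subsets carry the reduced structure. For a smooth affine group $K$, let $L_mK$ be the algebraic group with points $K(\CO/t^m)$. It is connected if $K$ is. In that case, the irreducible components of a $K(\CO)$-stable subvariety of $\Gr$ are again stable.

Let $N$ be the unipotent radical of $B$, let $W$ be the Weyl group with longest element $w_0$, and let $\rho$ be half the sum of the positive roots. For $\theta$ dominant, $\Gr^\theta=G(\CO)t^\theta e$ has dimension $\langle2\rho,\theta\rangle$. For any $\lambda$, the orbit $S^\lambda=N(\CK)t^\lambda e$ is stable under $B(\CO)$.

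\section{Preliminaries on Mirkovi\'c--Vilonen Cycles}\label{sec-MV}
In this section we fix a dominant coweight $\theta$, and write $\bB(\theta)$ for the set of MV cycles in $\Gr^\theta$.

\subsection{Dimensions}
The following is proved in \cite[\S3]{MV}.

\begin{thm}\label{thm-MV}
If $S^\lambda\cap\Gr^\theta$ is nonempty, it has pure dimension $\langle\rho,\theta+\lambda\rangle$. Its irreducible components index a basis of the $\lambda$-weight space of $V_\theta$. The set $S^\theta\cap\Gr^\theta$ is open in $\Gr^\theta$, and $S^{w_0\theta}\cap\Gr^\theta$ is a point.
\end{thm}

We will also need a standard remark on homogeneous fibrations.

\begin{lem}\label{lem-fib}
Let $K$ be a connected algebraic group, and let $E\to J$ be a $K$-equivariant morphism of varieties. Suppose that $K$ acts transitively on $J$ with connected stabilizers. For an irreducible locally closed $J'\subset J$, the map $w\mapsto w|_{J'}$ is a bijection from the irreducible components of $E$ to those of $E|_{J'}$. Moreover $\dim w|_{J'}=\dim w-\dim J+\dim J'$.
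\end{lem}

\begin{proof}
Fix $x\in J$. The orbit map $K\to J$ is flat with irreducible fibres, so the preimage $K'$ of $J'$ is irreducible. Its base change $K'\times E_x\to E|_{J'}$ is flat and surjective with irreducible fibres. Therefore the components of $E|_{J'}$ are the sets $K'w_x$, where $w_x$ runs over the components of $E_x$. Now compare $J'$ with $J$.
\end{proof}

\subsection{Strings}\label{ss-strings}
Fix a simple root $\alpha$. Put $P=P_\alpha$, and let $M\supset T$ be its Levi factor. The Iwasawa decomposition gives a $P(\CK)$-equivariant map $r:\Gr\to\Gr_M$. The preimage of each connected component of $\Gr_M$ is locally closed, and $r$ is a morphism on it. We have $S^\lambda=r^{-1}(S_M^\lambda)$.

Let $\mu$ be a coweight with $n=\langle\alpha,\mu\rangle\ge0$, and write $\mathbb P^1=P/B$. The stabilizer of $t^{s_\alpha\mu}e$ in $M(\CO)$ is the preimage of $(B\cap M)(\CO/t^n)$. This gives a $P(\CO)$-equivariant identification
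\begin{equation}\label{eq-jets}
\Gr_M^\mu=\mathbb P^1(\CO/t^n).
\end{equation}
For $0\le j\le n$, the set $J_j=\Gr_M^\mu\cap S_M^{\mu-j\check\alpha}$ consists of the jets that agree with the base point of $\mathbb P^1$ to order exactly $j$. It is irreducible of dimension $n-j$.

The next theorem is due to Braverman and Gaitsgory \cite{BG}; see \cite[\S3.3]{XZ} for positive characteristic.

\begin{thm}\label{thm-BG}
Let $\fz\in\bB(\theta)$ have weight $\lambda$. There are a unique $\mu$ and a unique irreducible component $\fc$ of $\Gr^\theta\cap r^{-1}(\Gr^\mu_M)$ such that $\fc\cap S^\lambda$ is a dense subset of $\fz$. For $0\le j\le n$, the set $\fc\cap r^{-1}(J_j)$ is dense in an MV cycle $\fz_j$. The rules
$$
e_\alpha\fz_j=\fz_{j-1},\qquad f_\alpha\fz_j=\fz_{j+1}\qquad(\fz_{-1}=\fz_{n+1}=0)
$$
make $\bB(\theta)$ into a crystal, which is isomorphic to the crystal of $V_\theta$.
\end{thm}

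We call $\fz_0,\dots,\fz_n$ the \emph{$\alpha$-string} of $\fz$. It follows from the theorem that only the cycle of weight $\theta$ is killed by all $e_\alpha$, and only the cycle of weight $w_0\theta$ is killed by all $f_\alpha$.

\section{The Irreducibility Theorem}\label{sec-irred}
In this section $H$ and $Z\subset\Gr^\theta$ are as in Theorem \ref{thm-irred}. Let $\fB(Z)$ be the set of irreducible components of the varieties $Z\cap S^\lambda$, for all $\lambda$. A component of $Z\cap S^\lambda$ has \emph{weight} $\lambda$.

\subsection{Transversality}

\begin{lem}\label{lem-trans}
Let $A\subset\Gr^\theta$ be irreducible, locally closed and $B(\CO)$-stable. Then every irreducible component of $Z\cap A$ has dimension
$$
\dim Z+\dim A-\dim\Gr^\theta .
$$
If $A$ is open, then $Z\cap A$ is nonempty.
\end{lem}

\begin{proof}
Choose $m$ such that $G(\CO)$ acts on $\Gr^\theta$ through $L_mG$. The action map $L_mG\times A\to\Gr^\theta$ is equivariant with homogeneous target, so it is flat. The multiplication $H\times B\to G$ is smooth, and hence so is $L_mH\times L_mB\to L_mG$. Thus
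$$
L_mH\times L_mB\times A\longrightarrow\Gr^\theta,\qquad(h,b,a)\longmapsto hba
$$
is a flat morphism of irreducible varieties. The preimage of $Z$ is therefore equidimensional, of the same codimension as $Z$. Since $Z$ and $A$ are stable, $(h,b,a)\mapsto(h,b,ba)$ identifies this preimage with $L_mH\times L_mB\times(Z\cap A)$. This proves the first assertion.

Let $A$ be open and $z\in Z$. The set of $g\in L_mG$ with $g^{-1}z\in A$ is nonempty and open, so it contains an element $hb$. Then $h^{-1}z\in Z\cap A$.
\end{proof}

\begin{cor}\label{cor-trans}
Let $b\in\fB(Z)$ have weight $\lambda$. Then
\begin{equation}\label{eq-dim}
\dim b=\dim Z-\langle\rho,\theta-\lambda\rangle .
\end{equation}
There is a unique MV cycle $\fz(b)$ containing $b$. Moreover, $b$ meets every nonempty $B(\CO)$-stable open subset of $\fz(b)$.
\end{cor}

\begin{proof}
The formula follows from Lemma \ref{lem-trans} and Theorem \ref{thm-MV}. The lemma also shows that $b$ cannot lie in a closed $B(\CO)$-stable subset of $S^\lambda\cap\Gr^\theta$ of dimension less than $\langle\rho,\theta+\lambda\rangle$. Apply this to the intersection of two MV cycles, and to the complement of the given open subset.
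\end{proof}

\subsection{Lifting strings}\label{ss-lift}
Fix $\alpha$, keep the notation of Section \ref{ss-strings}, and put $Q_\alpha=H\cap P_\alpha$. The groups $H\cap B$ and $Q_\alpha$ are smooth, being transversal intersections. The $Q_\alpha$-orbit of the base point of $\mathbb P^1$ is the open set
$$
\Omega_\alpha=(HB/B)\cap\mathbb P^1\cong Q_\alpha/(H\cap B).
$$
In particular $Q_\alpha$ is connected.

In terms of \eqref{eq-jets}, put $J^\circ=\Omega_\alpha(\CO/t^n)\subset\Gr_M^\mu$; this is a point if $n=0$. For large $m$, the group $L_mQ_\alpha$ acts transitively on $J^\circ$. The stabilizer of the base point is the preimage of $L_n(H\cap B)$, which is connected. Finally,
\begin{equation}\label{eq-J}
J_j\subset J^\circ\ \text{ for }j\geq1,\qquad J_0\cap J^\circ\ \text{ is open and dense in }J_0 .
\end{equation}

Let $b\in\fB(Z)$. Let $\mu$, $\fc$ and $\fz_0,\dots,\fz_n$ be attached to $\fz(b)$ by Theorem \ref{thm-BG}, and say $\fz(b)=\fz_j$. By Corollary \ref{cor-trans}, the generic point of $b$ lies in $\fc\cap r^{-1}(J_j)$.

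\begin{defn}
We call $b$ \emph{$\alpha$-regular} if $r$ maps its generic point into $J^\circ$, and \emph{$\alpha$-special} otherwise.
\end{defn}

By \eqref{eq-J}, an $\alpha$-special component has $j=0$ and $n\ge1$.

\begin{prop}\label{prop-string}
Suppose that $b$ is $\alpha$-regular. There is a unique irreducible component $w$ of $Z\cap r^{-1}(J^\circ)$ such that $w\cap r^{-1}(J_j)$ is dense in $b$. For $0\le i\le n$, the set $w\cap r^{-1}(J_i)$ is dense in an $\alpha$-regular element $b_i\in\fB(Z)$, and $\fz(b_i)=\fz_i$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem-fib} to the group $L_mQ_\alpha$ and the map $Z\cap r^{-1}(J^\circ)\to J^\circ$. The set $b\cap r^{-1}(J_j\cap J^\circ)$ is dense in $b$, so it is a component of $Z\cap r^{-1}(J_j\cap J^\circ)$. This gives the existence and uniqueness of $w$.

By the same lemma, $w\cap r^{-1}(J_i)$ is irreducible of dimension $\dim b+j-i$. By \eqref{eq-dim}, this is the dimension of $Z\cap S^{\mu-i\check\alpha}$. So its closure there is a component $b_i$.

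The set $\fc$ is closed in $\Gr^\theta\cap r^{-1}(\Gr_M^\mu)$ and contains the generic point of $b$. Hence it contains $w\cap r^{-1}(J_j)$. It is also $P(\CO)$-stable, while $w=Q_\alpha(\CO)\cdot(w\cap r^{-1}(J_j))$. Therefore $w\subset\fc$, and $b_i\subset\fz_i$ for all $i$. The regularity of $b_i$ is clear from its construction.
\end{proof}

In this situation we call $b_0,\dots,b_n$ a \emph{regular $\alpha$-string}. We put $e_\alpha b_i=b_{i-1}$ and $f_\alpha b_i=b_{i+1}$, with $b_{-1}=b_{n+1}=0$. By the uniqueness of $w$, any member of the string determines all the others.

\begin{prop}\label{prop-inj}
The map $\fB(Z)\to\bB(\theta)$, $b\mapsto\fz(b)$, is injective, and its image contains the cycle of weight $\theta$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-trans}, $Z\cap S^\theta$ is a nonempty open subset of $Z$. So $\fB(Z)$ has exactly one element of weight $\theta$.

Suppose that $\fz(b)=\fz(b')$ has weight $\lambda\neq\theta$. We argue by induction on $\langle\rho,\theta-\lambda\rangle$. Choose $\alpha$ with $e_\alpha\fz(b)\ne0$. Then $b$ and $b'$ are both $\alpha$-regular, and $\fz(e_\alpha b)=\fz(e_\alpha b')$ by Proposition \ref{prop-string}. By induction $e_\alpha b=e_\alpha b'$, and hence $b=b'$.
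\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-irred}]
Let $\fz$ be an MV cycle. By Lemma \ref{lem-trans} and Corollary \ref{cor-trans}, the components of $Z\cap\fz$ are exactly the $b\in\fB(Z)$ with $\fz(b)=\fz$, and they have the stated dimension. By Proposition \ref{prop-inj} there is at most one.
\end{proof}

\section{Colors and the Almost Multiplicity-one Property}\label{sec-colors}
From now on we assume (T1). Then $H\times B\to G$ is an open immersion, so Section \ref{sec-irred} applies. Since $HB$ is affine, its complement is a divisor. The group $Q_\alpha\cong\Omega_\alpha$ is connected of dimension one, so it is $\Gm$ or $\mathbb G_a$. We write $\pi_\alpha:G/B\to G/P_\alpha$ for the projection.

\subsection{Comparison with the finite field criterion}

\begin{prop}\label{prop-amo}
Suppose that $(G,H)$ is defined over $\mathbb F_q$ and satisfies \textup{(T1)}. Then it has the almost multiplicity-one property if and only if it satisfies \textup{(T2)}.
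\end{prop}

\begin{proof}
Call an $H$-orbit \emph{unipotent} if the reduced identity components of its stabilizers are unipotent. The open orbit in $G/B$ is unipotent. By \cite[Theorem 1.2]{CST}, the almost multiplicity-one property holds if and only if no other orbit in $G/B$ is unipotent.

If $Q_\alpha\cong\mathbb G_a$, then the point of $\mathbb P^1\smallsetminus\Omega_\alpha$ has stabilizer $Q_\alpha$. Its orbit is unipotent and not open.

Conversely, let $Hx$ have maximal dimension among the unipotent orbits that are not open. Its closure cannot be a union of fibres of every $\pi_\alpha$. So some $\pi_\alpha$ has finite fibres on $Hx$, and then $H\pi_\alpha(x)$ is unipotent. Its preimage is irreducible of dimension $\dim Hx+1$, and consists of unipotent orbits. These are finite in number \cite[Corollary 2.6]{Kn}, so one of them is dense in the preimage. By maximality that orbit is open in $G/B$. Hence the stabilizer of $\pi_\alpha(x)$ is conjugate to $Q_\alpha$, which is therefore not a torus.
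\end{proof}

\subsection{Normalization}
In the rest of the paper $(G,H)$ is of type T. Let $T'$ be the largest quotient torus of $H$, and embed $H$ diagonally in $G'=G\times T'$. The pair $(G',H)$ is of type T and has the same colors. We call it the \emph{normalization} of $(G,H)$.

\begin{lem}\label{lem-normalize}
The pair $(G',H)$ is normalized.
\end{lem}

\begin{proof}
Every character of $H$ extends to $G'$, so $H\backslash G'$ is quasi-affine \cite[Theorem 2.1]{Gr}.

Let $D$ be a color. Since $\operatorname{Pic}G$ is finite, a positive multiple of the preimage of $D$ in $G$ is the divisor of a function $f$. On $HB\cong H\times B$ this function is a unit. So, up to a scalar, $f(hb)=\xi(h)\chi(b)$ for characters $\xi$ and $\chi$. The function $(g,s)\mapsto f(g)\xi(s)^{-1}$ on $G'$ is then $f_{\chi'}$ for $\chi'=(\chi,\xi^{-1})$. Thus $\chi'$ is positive on $\nu_D$ and vanishes on the coweights of all other colors. This proves linear independence.
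\end{proof}

Until the end of Section \ref{sec-critical} we assume that $(G,H)$ is normalized. Let $x_0$ be the base point of $H\backslash G$. As $H$ is smooth, $\Gr_H=H(\CK)e$ is the set of $ge$ such that $x_0g$ is an $\CO$-point of $H\backslash G$. As $H\backslash G$ is quasi-affine, this is a locally closed condition.

\begin{lem}\label{lem-degree}
Let $h\in H(\CK)$, and let $m_D\ge0$ be the intersection number of $D$ with the arc $h^{-1}B\in(G/B)(\CK)=(G/B)(\CO)$. Then $he\in Y^\lambda$ for $\lambda=\sum_Dm_D\nu_D$. In particular, if $Y^\lambda$ is nonempty then $\lambda$ is a sum of $\len\lambda$ coweights $\nu_D$. Moreover $Y^0=\{e\}$.
\end{lem}

\begin{proof}
Write $h=ut^\lambda g$ with $u\in N(\CK)$ and $g\in G(\CO)$. Then $g^{-1}=h^{-1}ut^\lambda$ is an arc in $G$ lifting $h^{-1}B$, and $f_\chi(g^{-1})=t^{\langle\chi,\lambda\rangle}$. Taking valuations gives the formula. If $\lambda=0$, then all $m_D$ vanish. So $g^{-1}$ is an arc in $HB\cong H\times B$, and $h\in H(\CO)$.
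\end{proof}

\subsection{The points attached to the colors}
For each simple root $\alpha$, fix an isomorphism $\sigma_\alpha:\Gm\to Q_\alpha$, and put $y_\alpha^\pm=\sigma_\alpha(t)^{\pm1}e\in\Gr_H$.

\begin{lem}\label{lem-colors}
For each $\alpha$ there are two distinct colors $D_\alpha^\pm$, whose coweights $\nu_\alpha^\pm$ have the following properties.
\begin{itemize}
\item[(a)] $y_\alpha^\pm\in Y^{\nu_\alpha^\pm}$, and $\sigma_\alpha^{\pm1}$ is conjugate to $\nu_\alpha^\pm$ under $P_\alpha(\kk)$.
\item[(b)] $\langle\alpha,\nu_\alpha^\pm\rangle=1$ and $\nu_\alpha^-=-s_\alpha\nu_\alpha^+=\check\alpha-\nu_\alpha^+$.
\end{itemize}
Every color is of the form $D_\alpha^\pm$ for some $\alpha$.
\end{lem}

\begin{proof}
The torus $Q_\alpha$ acts on $\mathbb P^1$ with one free orbit and two fixed points. So the open set $HP_\alpha/B\cong H\times^{Q_\alpha}\mathbb P^1$ meets exactly two colors. The arc $\sigma_\alpha(t)^{\mp1}B$ meets one of them transversally, and meets no other color. Call that color $D_\alpha^\pm$. Lemma \ref{lem-degree} gives $y_\alpha^\pm\in Y^{\nu_\alpha^\pm}$.

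Since $Q_\alpha$ acts faithfully on $\mathbb P^1$, the cocharacter $\sigma_\alpha$ is conjugate under $P_\alpha(\kk)$ to some $\mu\in X_*(T)$ with $\langle\alpha,\mu\rangle=1$. The point $r(y_\alpha^+)\in\Gr_M^\mu=\mathbb P^1$ is fixed by $Q_\alpha$, so it is not the base point. Hence it lies in $J_0\subset S_M^\mu$, and $\nu_\alpha^+=\mu$. The same argument for $\sigma_\alpha^{-1}$ gives $\nu_\alpha^-=-s_\alpha\mu$.

Finally, a color $D$ cannot be a union of fibres of every $\pi_\alpha$. So $\pi_\alpha(D)=G/P_\alpha$ for some $\alpha$, and then $D$ meets $HP_\alpha/B$.
\end{proof}

By (b), no $\nu_D$ is antidominant, and every simple coroot has length $2$. Therefore
\begin{equation}\label{eq-len}
\len\gamma=\langle2\rho,\gamma\rangle\quad\text{for all $\gamma$ in the coroot lattice.}
\end{equation}

\section{The Critical Components}\label{sec-critical}
In this section $Z$ denotes an irreducible, locally closed, $H(\CO)$-stable subset of some $\Gr_H\cap\Gr^\theta$. Every irreducible component of $Y^\lambda\cap\Gr^\theta$ belongs to $\fB(Z)$ for some component $Z$ of $\Gr_H\cap\Gr^\theta$.

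\subsection{The dimension bound}
A special component can be translated to a smaller length.

\begin{lem}\label{lem-translate}
Let $b\in\fB(Z)$ be $\alpha$-special of weight $\lambda$. For a suitable sign $\epsilon$, a dense open subset of $\sigma_\alpha(t)^\epsilon b$ lies in some $Y^{\lambda'}$ with $\len\lambda'\le\len\lambda-1$.
\end{lem}

\begin{proof}
The element $\sigma_\alpha(t)\in H(\CK)\cap P(\CK)$ preserves $\Gr_H$ and commutes with $r$. A general $y\in b$ has $r(y)\in\Gr_M^\lambda\smallsetminus J^\circ$, where $n=\langle\alpha,\lambda\rangle\ge1$.

Consider the Bruhat--Tits tree of the adjoint group $\mathrm{PGL}_2$ of $M$, with base vertex $o$. Then $\Gr_M^\lambda$ is the sphere of radius $n$ about $o$. Under \eqref{eq-jets}, reduction modulo $t$ records the first edge of the geodesic from $o$. The two points of $\mathbb P^1\smallsetminus\Omega_\alpha$ are the edges leading to $\sigma_\alpha(t)^{\pm1}o$. So the geodesic from $o$ to $r(y)$ passes through $\sigma_\alpha(t)^{-\epsilon}o$ for some $\epsilon$. It follows that $r(\sigma_\alpha(t)^\epsilon y)\in\Gr_M^{\mu'}$, where
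$$
\langle\alpha,\mu'\rangle=n-1,\qquad\mu'-\lambda\in\epsilon\nu_\alpha^++\mathbb Z\check\alpha .
$$
The linear forms $\len$ and $\alpha$ agree on $\nu_\alpha^+$ and on $\check\alpha$. Hence $\len\mu'=\len\lambda-1$. The point $\sigma_\alpha(t)^\epsilon y$ lies in $S^{\lambda'}$ with $\lambda'=\mu'-j\check\alpha$ for some $j\ge0$. Both $\epsilon$ and $j$ are constant on a dense open subset of $b$.
\end{proof}

\begin{lem}\label{lem-three}
Let $b\in\fB(Z)$ have weight $\lambda$. At least one of the following holds:
\begin{itemize}
\item[(a)] for some $\alpha$, the component $b$ is $\alpha$-regular and $f_\alpha b\ne0$;
\item[(b)] for some $\alpha$, the component $b$ is $\alpha$-special;
\item[(c)] $\lambda=w_0\theta$, and $b$ is a point.
\end{itemize}
\end{lem}

\begin{proof}
If (a) and (b) fail, then $f_\alpha\fz(b)=0$ for all $\alpha$, by Proposition \ref{prop-string}. So $\fz(b)$ is the point of weight $w_0\theta$.
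\end{proof}

\begin{prop}\label{prop-bound}
Let $\lambda\ne0$. Then $Y^\lambda$ meets only finitely many $\Gr^\theta$, and every $b\in\fB(Z)$ of weight $\lambda$ satisfies
\begin{equation}\label{eq-bound}
2\dim b\le\len\lambda-1 .
\end{equation}
If equality holds and $b$ is $\alpha$-special, then $b$ is one of the points $y_\alpha^\pm$.
\end{prop}

\begin{proof}
We may assume that $Y^\lambda$ is nonempty, and we use induction on $\len\lambda\geq1$. Let $b\in\fB(Z)$ have weight $\lambda$, where $Z\subset\Gr^\theta$. Note that $\theta\ne0$. We follow the cases of Lemma \ref{lem-three}.

In case (a), the component $f_\alpha b\subset Y^{\lambda-\check\alpha}\cap\Gr^\theta$ has dimension $\dim b-1$. Its weight is nonzero, because $Y^0=\{e\}$ and $\theta\neq0$. So \eqref{eq-bound} follows by induction.

In case (b), take $\epsilon$ and $\lambda'$ from Lemma \ref{lem-translate}. If $\lambda'\neq0$, induction gives $2\dim b\le\len\lambda-2$. If $\lambda'=0$, then $b$ is the point $\sigma_\alpha(t)^{-\epsilon}e$. This proves \eqref{eq-bound}, and also the last assertion.

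In case (c), we have $\dim b=0$, and \eqref{eq-bound} is clear.

In all cases, either $\theta=w_0\lambda$, or $\Gr^\theta$ meets a set $Y^{\lambda'}$ or $\sigma_\alpha(t)^{\pm1}Y^{\lambda'}$ with $\len\lambda'<\len\lambda$. By Lemma \ref{lem-degree}, only finitely many of these sets are nonempty, and by induction they are of finite type. So only finitely many $\theta$ occur.
\end{proof}

\begin{cor}\label{cor-point}
For each color $D$, the set $Y^{\nu_D}$ is a single point $y_D$. It lies in $\Gr^\theta$, where $\theta$ is the dominant conjugate of $\nu_D$.
\end{cor}

\begin{proof}
Write $D=D_\alpha^\pm$. By Proposition \ref{prop-bound}, the set $Y^{\nu_D}$ is finite. Let $y$ be one of its points, and let $Z=H(\CO)y$. Then $b=\{y\}$ belongs to $\fB(Z)$, with equality in \eqref{eq-bound}.

If $b$ were $\alpha$-regular, then $f_\alpha b\ne0$, since $\langle\alpha,\nu_D\rangle>0$. Its weight would have length $-1$, contrary to Lemma \ref{lem-degree}. So $b$ is $\alpha$-special, and $y\in\{y_\alpha^+,y_\alpha^-\}$. These two points have different weights. Lemma \ref{lem-colors}(a) completes the proof.
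\end{proof}

\subsection{The cycles $Z_\theta$}
By \eqref{eq-dim} and \eqref{eq-len}, every $b\in\fB(Z)$ of weight $\lambda$ satisfies
\begin{equation}\label{eq-defect}
\len\lambda-2\dim b=\len\theta-2\dim Z .
\end{equation}
We call $Z$ \emph{critical} if this number is $1$. Equivalently, equality holds in \eqref{eq-bound} for one, and hence for every, $b\in\fB(Z)$. Let $\bB(\theta)^+\subset\bB(\theta)$ be the set of MV cycles whose weight has positive length.

\begin{prop}\label{prop-surj}
If $Z\subset\Gr^\theta$ is critical, then $\theta\in\Theta$, and $b\mapsto\fz(b)$ is a bijection from $\fB(Z)$ onto $\bB(\theta)^+$.
\end{prop}

\begin{proof}
Choose $b\in\fB(Z)$ whose weight has minimal length. Case (a) of Lemma \ref{lem-three} is excluded by minimality. In case (c) the weight would be antidominant of length $1$. It would then equal some $\nu_D$, which is impossible. So $b$ is $\alpha$-special for some $\alpha$, and it is one of the points $y_\alpha^\pm$. Hence $\theta\in\Theta$ by Corollary \ref{cor-point}.

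The map is injective by Proposition \ref{prop-inj}, and it lands in $\bB(\theta)^+$ by \eqref{eq-defect}. Let $\fz\in\bB(\theta)^+$ have weight $\lambda$. We show by induction on $\langle\rho,\theta-\lambda\rangle$ that $\fz$ is in the image. For $\lambda=\theta$ this is part of Proposition \ref{prop-inj}.

Otherwise, choose $\alpha$ with $e_\alpha\fz\ne0$. By induction $e_\alpha\fz=\fz(b')$ for some $b'\in\fB(Z)$. The weight of $b'$ has length greater than $2$, so $b'$ is not one of the points $y_\alpha^\pm$. By Proposition \ref{prop-bound} it is $\alpha$-regular. Proposition \ref{prop-string} now gives $\fz=\fz(f_\alpha b')$.
\end{proof}

\begin{prop}\label{prop-Z}
Let $\theta\in\Theta$. Exactly one irreducible component $Z_\theta$ of $\Gr_H\cap\Gr^\theta$ is critical. For every color $D$ with $\nu_D\in W\theta$, the orbit $H(\CO)y_D$ is dense in $Z_\theta$.
\end{prop}

\begin{proof}
Fix such a color $D$. If $Z\subset\Gr_H\cap\Gr^\theta$ contains $y_D$, then $\{y_D\}\in\fB(Z)$, and $Z$ is critical by \eqref{eq-defect}. This applies to the orbit $H(\CO)y_D$ and to any component containing it.

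Conversely, let $Z$ be a critical component of $\Gr_H\cap\Gr^\theta$. The coweight $\nu_D$ is a weight of $V_\theta$ of length $1$, so $Z$ meets $S^{\nu_D}$ by Proposition \ref{prop-surj}. Hence $Z$ contains $y_D$ and its orbit. Both $Z$ and the orbit are critical, so they have the same dimension.
\end{proof}

\subsection{Conclusion}\label{ss-conclusion}
A critical component of $Y^\lambda$ has a dense open subset in a unique $\Gr^\theta$. By Proposition \ref{prop-bound}, its intersection with $\Gr^\theta$ is an irreducible component of $Y^\lambda\cap\Gr^\theta$. By \eqref{eq-defect}, any component of $\Gr_H\cap\Gr^\theta$ containing that intersection is critical. Propositions \ref{prop-surj} and \ref{prop-Z} therefore give weight-preserving bijections
\begin{equation}\label{eq-bij}
\fB^+\ \xleftarrow{\ \sim\ }\ \bigsqcup_{\theta\in\Theta}\fB(Z_\theta)\ \xrightarrow{\ \sim\ }\ \bigsqcup_{\theta\in\Theta}\bB(\theta)^+ ,
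\end{equation}
where the left arrow takes closures in $Y^\lambda$.

We can now describe the crystal of \cite[\S7]{SW}. Put $\fB=\fB^+\sqcup\{b^\vee:b\in\fB^+\}$, with $\wt(b^\vee)=-\wt(b)$. Its $\alpha$-strings, listed from top to bottom, are:
\begin{itemize}
\item the regular $\alpha$-strings $b_0,\dots,b_n$ in $\fB^+$, obtained by moving the image in $\Gr_M$ while keeping the component of the fibre;
\item their duals $b_n^\vee,\dots,b_0^\vee$;
\item the two strings $y_\alpha^+,(y_\alpha^-)^\vee$ and $y_\alpha^-,(y_\alpha^+)^\vee$.
\end{itemize}
By Proposition \ref{prop-bound} and the proof of Corollary \ref{cor-point}, the $\alpha$-special elements of $\fB^+$ are exactly $y_\alpha^\pm$. So these strings partition $\fB$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-colors}(b), the set $\Theta$ is stable under $\theta\mapsto\theta^*=-w_0\theta$. Each $V_\theta$ with $\theta\in\Theta$ has a weight of length $1$, so all its weights have odd length by \eqref{eq-len}.

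If $\theta\ne\theta^*$, then $V_\theta\oplus V_{\theta^*}$ is symplectic. If $\theta=\theta^*$, then $2\theta=\theta-w_0\theta$ lies in the coroot lattice, and $\langle2\rho,\theta\rangle=\len\theta$ is odd. The invariant form on $V_\theta$ has sign $(-1)^{\langle2\rho,\theta\rangle}$, so it is symplectic. The resulting form on $V_H$ pairs opposite weights, and no weight has length $0$. This proves (i).

Part (ii) follows from Proposition \ref{prop-bound}. Part (iii) follows from Proposition \ref{prop-Z}, Theorem \ref{thm-irred} and \eqref{eq-bij}.

For (iv), identify the dual crystal of $\bB(\theta)$ with $\bB(\theta^*)$, and extend \eqref{eq-bij} by $b^\vee\mapsto\fz(b)^\vee$. Since no weight has length $0$, we get a weight-preserving bijection $\fB\to\bigsqcup_{\theta\in\Theta}\bB(\theta)$. By Proposition \ref{prop-string}, it carries regular $\alpha$-strings, and hence their duals, onto $\alpha$-strings.

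It remains to consider the last two strings. Let $\theta$ be the dominant conjugate of $\nu_\alpha^\pm$. As $y_\alpha^\pm$ is $\alpha$-special, $\fz(y_\alpha^\pm)$ is the top of its $\alpha$-string in $\bB(\theta)$. That string has two elements, and the second has weight $s_\alpha\nu_\alpha^\pm=-\nu_\alpha^\mp$. The element $\fz(y_\alpha^\mp)^\vee$ also lies in $\bB(\theta)$ and has this weight. Since the weight is extremal, the two elements coincide. Thus the bijection is an isomorphism of crystals, and Theorem \ref{thm-BG} identifies its target with the crystal of $V_H$.
\end{proof}

\begin{rmk}\label{rm-frob}
Suppose that $(G,H)$ is defined over $\mathbb F_q$. By Lang's theorem we may choose $(B,T)$ over $\mathbb F_q$. The bijection \eqref{eq-bij} involves no further choice, so it commutes with Frobenius. If $G$ is split and the colors are defined over $\mathbb F_q$, then Frobenius fixes each $y_D$, hence each $Z_\theta$, and also each MV cycle. In that case every critical component is defined over $\mathbb F_q$.
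\end{rmk}

\section{Application to Unramified $L$-factors}\label{sec-L}
In this section $G$ is split over $\mathbb F_q$, and $X$ is an affine spherical $G$-variety whose open orbit $H\backslash G$ is of type T. We impose the standing assumptions of \cite[\S2]{SW}; they hold for the reductions, at almost all primes, of such a variety in characteristic $0$. To simplify the formulas, we suppose that the $B$-stable prime divisors are defined over $\mathbb F_q$. The pair need not be normalized. We form $\fB^+$, $\fB$ and $V_H^+$ for its normalization, and project the weights to $X_*(T)$.

Let $\Phi_X$ be the IC function on $X(\mathbb F_q[[t]])$, defined in \cite{BNS}. Let
$$
R_X=\sum_\lambda R_X(\lambda)e^\lambda
$$
be the generating series of its integrals over the horocycles $x_0Nt^\lambda$, with the unitary normalization of \cite[\S1.1]{SW}. For example, if the pair is normalized and $X$ is the affine closure of $H\backslash G$ and is factorial, then
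$$
R_X(\lambda)=q^{-\len(\lambda)/2}\sum_{y\in S^\lambda(\mathbb F_q)}\Phi_X(x_0y),\qquad\Phi_X(x_0)=1 .
$$

Sakellaridis and Wang attach to the weight monoid of $X$ an explicit finite set $\mathcal D^G_{\mathrm{sat}}(X)$ of antidominant coweights. Let $V_\partial$ be the direct sum of the irreducible representations of $\check G$ with these lowest weights. We use the following results from \cite[\S1.1, \S7.1, \S9]{SW}.

\begin{thm}[Sakellaridis--Wang]\label{thm-SW}
The crystal $\fB_X$ of $X$ is the disjoint union of $\fB$ and the crystals of $V_\partial$ and $V_\partial^*$. Let $\fB_X^+$ be the union of $\fB^+$ and the crystal of $V_\partial$. Then
$$
R_X=\frac{\prod_{\check\alpha>0}(1-q^{-1}e^{\check\alpha})}{\prod_{b\in\fB_X^+}(1-q^{-1/2}e^{\wt b})}.
$$
The spectral measure of $\Phi_X$ on the compact form of $\check T$ is a Haar measure multiplied by
$$
\frac{\prod_{\check\alpha}(1-e^{\check\alpha})}{\prod_{b\in\fB_X}(1-q^{-1/2}e^{\wt b})},
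$$
where $\check\alpha$ now runs over all coroots.
\end{thm}

For $\chi\in\check T$ and a representation $V$ of $\check T$, put $L(s,\chi,V)=\det(1-q^{-s}\chi\mid V)^{-1}$. Let $\check{\mathfrak n}\subset\check{\mathfrak g}$ be the sum of the positive root spaces.

\begin{cor}\label{cor-L}
Put $V_X=V_H\oplus V_\partial\oplus V_\partial^*$ and $V_X^+=V_H^+\oplus V_\partial$. Then $V_X$ is a symplectic representation of $\check G$ with crystal $\fB_X$, and $V_X^+$ is a Lagrangian subspace. We have
$$
R_X(\chi)=\frac{L(\frac12,\chi,V_X^+)}{L(1,\chi,\check{\mathfrak n})}.
$$
The density of the spectral measure of $\Phi_X$ with respect to the unramified Plancherel measure of $G(\mathbb F_q((t)))$ is a constant multiple of
$$
\frac{L(\frac12,\chi,V_X)}{L(1,\chi,\check{\mathfrak g})}.
$$
\end{cor}

\begin{proof}
The assertions on $V_X$ and $V_X^+$ follow from Theorem \ref{thm-main}(i), (iv) and Theorem \ref{thm-SW}. By Theorem \ref{thm-main}(iii), the weights of $\fB_X^+$, counted with multiplicity, are those of $V_X^+$. Substitute this in Theorem \ref{thm-SW}. For the last assertion, use Macdonald's formula, by which the unramified Plancherel measure is a Haar measure multiplied by $\prod_{\check\alpha}(1-e^{\check\alpha})/(1-q^{-1}e^{\check\alpha})$.
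\end{proof}

\begin{thebibliography}{BFGM}

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BNS]{BNS} A. Bouthier, B. C. Ng\^o and Y. Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. \textbf{138} (2016), 81--108.

\bibitem[BFGM]{BFGM} A. Braverman, M. Finkelberg, D. Gaitsgory and I. Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{8} (2002), 381--418.

\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, \emph{Crystals via the affine Grassmannian}, Duke Math. J. \textbf{107} (2001), 561--575.

\bibitem[CST]{CST} F. Chen, F. Shi and S. Tan, \emph{Almost multiplicity-one property of spherical varieties over finite fields}, arXiv preprint, 2026.

\bibitem[Gr]{Gr} F. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. 1673, Springer, 1997.

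\bibitem[Kl]{Kl} S. Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Kn]{Kn} F. Knop, \emph{On the set of orbits for a Borel subgroup}, Comment. Math. Helv. \textbf{70} (1995), 285--309.

\bibitem[LW]{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Symmetric spaces over a finite field}, The Grothendieck Festschrift, Vol. III, Birkh\"auser, 1990, 57--81.

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\bibitem[Re]{Re} M. Reeder, \emph{On the restriction of Deligne--Lusztig characters}, J. Amer. Math. Soc. \textbf{20} (2007), 573--602.

\bibitem[Sa1]{Sa1} Y. Sakellaridis, \emph{Spherical varieties and integral representations of $L$-functions}, Algebra Number Theory \textbf{6} (2012), 611--667.

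\bibitem[Sa2]{Sa2} Y. Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. \textbf{135} (2013), 1291--1381.

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[SW]{SW} Y. Sakellaridis and J. Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. \textbf{35} (2022), 799--910.

\bibitem[Sh]{Sh} F. Shi, \emph{Periods of Deligne--Lusztig characters associated to spherical varieties}, arXiv:2409.16853.

\bibitem[WZ]{WZ} C. Wan and L. Zhang, \emph{Periods of automorphic forms associated to strongly tempered spherical varieties}, arXiv:2102.03695.

\bibitem[XZ]{XZ} L. Xiao and X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\end{thebibliography}

\end{document}
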